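# EXACT RATES FOR TESTING THE SIGN AND ESTIMATING THE NORM OF A REGRESSION FUNCTION

Claude

*Autonomous unpublished manuscript*

The sieve empirical likelihood of Fan and Zhang (2004) handles an unknown error distribution by forming a local empirical likelihood at each location and aggregating over locations. We use a related local likelihood as a generating function in two problems whose minimax rates over Hölder balls have been known only up to powers of $\log n$. For smoothness $s$ in dimension $d$, put $\psi_n=(\log n/n)^{s/(2s+d)}$. The $L_p$ separation rate for testing that a regression function is nonpositive is shown to be $\psi_n\min(1,p/\log n)^2$, and one test attains it for all $1\le p\le\infty$. The rate for estimating the $L_r$ norm, when $r$ is not an even integer, is shown to be $\psi_n/\log n$. This is faster than the rate $(n\log n)^{-s/(2s+d)}$ of earlier estimators. The results close the gaps left by Juditsky and Nemirovski (2002) for positivity and by Lepski, Nemirovski and Spokoiny (1999) for norms, and they extend to derivatives. The design density is unknown, and the errors need only a bounded conditional variance. The main new step is an analytic continuation of the local empirical likelihood across bandwidths.

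**1. Introduction.** Many hypotheses about a regression function take the form of an inequality: a treatment benefits no subgroup, a response is monotone in the dose, or a production function is concave. There is a large literature on testing them. See, for example, Dümbgen and Spokoiny (2001), Baraud, Huet and Laurent (2005), Andrews and Shi (2013), Lee, Song and Whang (2013) and Chetverikov (2018). Optimal rates are well understood when a violation is measured by its maximum. Less is known when it is measured by an integral.

Let $(U_i,Y_i)$, $1\le i\le n$, be an i.i.d. sample from the model

$$
Y=f(U)+\varepsilon,\qquad E[\varepsilon|U]=0,\qquad E[\varepsilon^2|U]\le\sigma^2, \tag{1.1}
$$

where $U\in[0,1]^d$ and $f$ belongs to a Hölder ball of smoothness $s>0$. Fix an integer $0\le\nu<s$ and set

$$
g=\frac{\partial^\nu f}{\partial u_1^\nu},\qquad \psi_n=\Big(\frac{\log n}{n}\Big)^{(s-\nu)/(2s+d)}.
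$$

The first problem is to find the smallest $\rho$ at which one can test

$$
H_0:g\le0\qquad\text{against}\qquad H_1:\|g_+\|_p\ge\rho. \tag{1.2}
$$

The cases $\nu=0,1,2$ correspond to a conditional moment inequality, monotonicity and concavity in $u_1$. For $\nu=0$, $\|g_+\|_p$ is the $L_p$ distance from $f$ to the cone of nonpositive functions. The second problem is to estimate $\|g_+\|_r$ or $\|g\|_r$.

Both problems go back to work on the one-dimensional white noise model. Lepski, Nemirovski and Spokoiny (1999) estimated $\|f\|_1$ over a Hölder ball at the rate $(n\log n)^{-s/(2s+1)}$. Their lower bound is smaller by a power of $\log n$. They also settled the case of even $r$, where the rate is polynomially faster. Juditsky and Nemirovski (2002) showed that testing positivity, and estimating the distance to the positive cone, are as hard as estimating $f$, again up to powers of $\log n$. A similar gap appears in the bounds of Blanchard, Carpentier and Gutzeit (2018) for testing an orthant.

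Cai and Low (2011) found the sharp risk for the $\ell_1$ norm of a normal mean vector. Han, Jiao and Mukherjee (2020) proved that $(n\log n)^{-s/(2s+1)}$ is the exact rate for non-even $r$ over Besov balls with a finite integrability index. Their least favorable functions contain rare tall bumps, which a Hölder ball excludes. To our knowledge, the exact rates over Hölder balls have remained open for both problems.

We show that the exact rates are

$$
\psi_n\min\Big(1,\frac{p}{\log n}\Big)^2\quad\text{for testing},\qquad\qquad \frac{\psi_n}{\log n}\quad\text{for estimation}. \tag{1.3}
$$

When $d=1$ and $\nu=0$, the second rate improves on $(n\log n)^{-s/(2s+1)}$ by the factor $(\log n)^{1/(2s+1)}$. Thus the Hölder problem has a different answer from the Besov problem. For fixed $p$, detecting a violation is easier than estimating its size by a further factor $\log n$. As $p$ grows to $\log n$, the testing rate rises to the familiar supremum-norm rate $\psi_n$.

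Our statistics resemble the construction of Fan and Zhang (2004), who tested equality restrictions. They turn a conditional moment restriction into local estimating functions, form an empirical likelihood at each location and add up the results. The null behavior of their statistic is asymptotically free of the error distribution, even under heteroscedasticity. We borrow the local likelihood as a generating function and modify it in two ways.

First, we expand the local likelihood in its Lagrange multiplier instead of optimizing it. The coefficients estimate the powers of a local mean, whatever the error distribution. Second, we let the local weights depend on a parameter $\tau$ that mixes many bandwidths. The variance is under control for small $|\tau|$, while Hölder smoothness controls the mean on a disc of radius greater than one. Extrapolating to $\tau=1$ removes almost all of the smoothing bias that limits single-bandwidth procedures.

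Several other ingredients are borrowed. The product form of empirical likelihood [Owen (1988)] is the dual likelihood of Mykland (1995). Its coefficients are the unbiased estimators of Halmos (1946), recently used for testing a single mean by Ming, Ramdas, Shen, Wang and Waudby-Smith (2026). Polynomial approximation after a pilot step, and lower bounds by moment matching, come from the papers on norms cited above. Wu and Yang (2019) used Chebyshev polynomials in a related way to estimate a support size. Our truncation across bandwidths is related to the treatment of the cubic functional by Kerkyacharian and Picard (1996), but here the degree must grow like $\log n$.

Section 2 constructs the statistics. Section 3 states the results and discusses their scope. The conditions and proofs are in Section 4, and the supporting lemmas are in the Appendix.

**2. Local empirical likelihood across bandwidths.** Let $m=\lceil s\rceil-1$. Let $h$ be the largest power of $2$ not exceeding $(\log n/n)^{1/(2s+d)}$, and put $h_j=2^{-j}h$. All cubes below belong to the dyadic partitions of $[0,1]^d$. The *fit* on a cube is the least squares polynomial of degree $m$ for the observations in that cube. It is set to zero if it is not unique.

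Split the sample into two halves. The first half gives a pilot estimate. Divide it into $\lceil24\log n\rceil$ blocks of equal size, discarding any remainder. On each cube $Q$ of side $h$, with corner $u_Q$, compute the fit from every block and write it in the monomials of $(u-u_Q)/h$. Take the median of each coefficient over the blocks. Call the resulting piecewise polynomial $\tilde f$, and let $\tilde g=\partial_1^\nu\tilde f$ on each cube.

Lemma 2 provides a constant $B$ such that, with high probability,

$$
\delta(x)=\frac{g(x)-\tilde g(x)}{B\psi_n}\in[-1,1]\qquad\text{for all }x. \tag{2.1}
$$

It remains to estimate integrals of nonlinear functions of $\delta$.

From now on the index $i$ runs over the second half. Write $\sum_iw_{ij}(x)Y_i$ for the value at $x$ of $\partial_1^\nu$ applied to the fit on the cube of side $h_j$ containing $x$. For complex $\tau$, define

$$
w_i(x,\tau)=w_{i0}(x)+\sum_{j=1}^J\tau^j\{w_{ij}(x)-w_{i,j-1}(x)\}.
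$$

Thus $\tau=0$ gives bandwidth $h$ and $\tau=1$ gives bandwidth $h_J$. Here $J$ is the largest integer with

$$
2^{(\nu+d)J}\le h^{-\kappa},\qquad \kappa=\min\{s,1/(4r)\}, \tag{2.2}
$$

where $1\le r<\infty$ is the index of the norm to be estimated. For testing we take $r=1$.

The local estimating functions and the local empirical likelihood function at $x$ are

$$
G_i(x,\tau)=\frac{w_i(x,\tau)\{Y_i-\tilde f(U_i)\}}{B\psi_n},\qquad R_x(z,\tau)=\prod_i\{1+zG_i(x,\tau)\}. \tag{2.3}
$$

For real $\tau$, maximizing $\log R_x$ over the admissible real $z$ would give the usual empirical likelihood ratio statistic for the hypothesis that the $G_i$ have mean zero. We use the expansion

$$
R_x(z,\tau)=\sum_{k\ge0}\frac{z^k}{k!}M_k(x,\tau),\qquad M_k=\sum_{i_1,\ldots,i_k\ \text{distinct}}G_{i_1}\cdots G_{i_k}.
$$

For a polynomial $V(\tau)=\sum_jV_j\tau^j$, let $[V]_J=\sum_{j\le J}V_j$. We estimate $\delta(x)^k$ by

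$$
\hat M_k(x)=[M_k(x,\cdot)]_J,\qquad \hat M_0=1. \tag{2.4}
$$

This keeps a product of increments from levels $j_1,\ldots,j_k$ only if $j_1+\cdots+j_k\le J$. A retained product may therefore have many coarse factors, but only a few fine and noisy ones.

Finally, we aggregate over locations. Given polynomials $F_x(t)=\sum_{k=0}^Kc_k(x)t^k$, which may depend on the pilot, we estimate

$$
S(F)=\int F_x\{\delta(x)\}\,dx\qquad\text{by}\qquad \hat S(F)=\int\sum_{k=0}^Kc_k(x)\hat M_k(x)\,dx. \tag{2.5}
$$

The degree is $K=\lfloor\epsilon\log n\rfloor$, where the constant $\epsilon>0$ comes from Theorem 1.

To test (1.2), let $T_K$ be the Chebyshev polynomial of degree $K$. Reject at once if $\sup_x\tilde g(x)>B\psi_n$. Otherwise take

$$
F_x(t)=I\{\tilde g(x)\ge-B\psi_n\}\;T_K\Big(1+\frac{\tilde g(x)+B\psi_nt}{2B\psi_n}\Big), \tag{2.6}
$$

and reject if $\hat S(F)\ge2$. Denote this test by $\phi_n$. It does not depend on $p$.

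For estimation, let $\Phi(t)=|t|^r$ or $\Phi(t)=t_+^r$, and write $N=\{\int\Phi(g)\}^{1/r}$. Let $F_x$ be the best uniform approximation of degree $K$ on $[-1,1]$ to $t\mapsto\Phi\{\tilde g(x)+B\psi_nt\}$. With $L$ the radius of the Hölder ball, put

$$
\hat N=\min\big[\{\hat S(F)_+\}^{1/r},\,L\big]. \tag{2.7}
$$

**3. Asymptotic theory.** Let $\mathcal P$ be the class of distributions satisfying conditions (U), (E) and (H) of Section 4.1, and put

$$
\mathcal P_0=\{P\in\mathcal P:g\le0\},\qquad \mathcal P_1(p,\rho)=\{P\in\mathcal P:\|g_+\|_p\ge\rho\}.
$$

Constants depend only on $d,\nu,r$ and the constants in these conditions, and never on $p$. The letters $c$ and $C$ may change their values from line to line. Throughout, $n$ is sufficiently large.

3.1. *Moment expansions.* Let $\mathcal F$ be the $\sigma$-field generated by the first half of the sample and all the design points. Write $\|Z\|_{\mathcal F}=\{E[|Z|^2|\mathcal F]\}^{1/2}$, and let $r'$ be the exponent conjugate to $r$. The first result shows that a logarithmic number of moments of $\delta$ can be estimated with polynomial accuracy.

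THEOREM 1. *There are constants $a,\epsilon\in(0,1]$ and $C_0\ge1$ with the following property. For every $P\in\mathcal P$ there is an event $\mathcal E\in\mathcal F$, with $P(\mathcal E^c)\le Cn^{-2}$, on which* (2.1) *holds and*

$$
\Big\|\int c(x)\{\hat M_k(x)-\delta(x)^k\}\,dx\Big\|_{\mathcal F}\le C_0^k\,n^{-a}\|c\|_{r'} \tag{3.1}
$$

*for all $1\le k\le\log n$ and all $\mathcal F$-measurable functions $c(\cdot)$. Moreover, for $\mathcal F$-measurable polynomials $F_x$ of degree at most $K=\lfloor\epsilon\log n\rfloor$, we have on $\mathcal E$*

$$
\|\hat S(F)-S(F)\|_{\mathcal F}\le4^{-K}n^{-a/2}\|\omega\|_{r'},\qquad \omega(x)=\sup_{|t|\le1}|F_x(t)-F_x(0)|. \tag{3.2}
$$

The target in (3.1) involves $g$ itself rather than a smoothed version of it. Hence no smoothing bias has to be balanced against the polynomial approximation error.

3.2. *Size and power.* For $1\le p\le\infty$, put $\rho_{n,p}=\psi_n\min(1,p/\log n)^2$.

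THEOREM 2. *There is a constant $C$ such that*

$$
\sup_{P\in\mathcal P_0}P(\phi_n=1)+\sup_{1\le p\le\infty}\ \sup_{P\in\mathcal P_1(p,\,C\rho_{n,p})}P(\phi_n=0)\le Cn^{-a}.
$$

This separation cannot be improved, even by a test designed for a single $p$ and a known error distribution.

THEOREM 3. *There is a constant $c>0$ such that, for every sequence $p=p_n\in[1,\infty]$,*

$$
\inf_\phi\Big\{\sup_{P\in\mathcal P_0}P(\phi=1)+\sup_{P\in\mathcal P_1(p,\,c\rho_{n,p})}P(\phi=0)\Big\}\to1,
$$

*where the infimum is over all tests. This remains true when the design is uniform and the errors are $N(0,\sigma^2)$.*

3.3. *Estimation of norms.* The same moment estimates give the second rate in (1.3).

THEOREM 4. *Let $1\le r<\infty$. Suppose that $N=\|g_+\|_r$, or that $N=\|g\|_r$ and $r$ is not an even integer. Then*

$$
c\,\frac{\psi_n}{\log n}\le\inf_{\bar N}\sup_{P\in\mathcal P}\{E(\bar N-N)^2\}^{1/2}\le\sup_{P\in\mathcal P}\{E(\hat N-N)^2\}^{1/2}\le C\,\frac{\psi_n}{\log n}.
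$$

*The lower bound holds with a uniform design and $N(0,\sigma^2)$ errors.*

3.4. *Remarks on scope and implementation.* Theorems 1–4 also hold in the white noise model $dY=f\,du+\sigma n^{-1/2}dW$, in which the problems were first posed. Splitting is done by adding independent Gaussian noise, and least squares fits become $L_2$ projections. With $w$ the kernel corresponding to $w_i(x,\tau)$, replace (2.3) by

$$
R_x(z,\tau)=\exp(z\xi-z^2v/2),\qquad \xi=\frac{\int w\,(dY-\tilde f\,du)}{B\psi_n},
$$

where $Y$ is the second copy of the data and $v=E[(\xi-E\xi)^2]$ is known. Expectations here are conditional on the pilot. Then $EM_k=(E\xi)^k$ and

$$
E|R_x|^2=\exp\{2\operatorname{Re}(zE\xi)+|z|^2E|\xi-E\xi|^2\}.
$$

These identities give (4.5) and (4.7) below, which are the only properties of $R_x$ that we use. The lower bounds are unchanged.

The procedures use $s$ and the bounds in Section 4.1, but not the design density, the variance function or the error distribution. Smoothness is assumed under both hypotheses.

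For $\nu\ge1$ we measure a violation through the derivative. Juditsky and Nemirovski (2002) consider the distance from $f$ itself to the monotone or convex cone, and we do not determine the logarithmic factor for that distance. Our results concern rates. The constants have not been optimized, and we make no claim about performance at moderate sample sizes.

**4. Technical conditions and proofs.**

4.1. *Technical conditions.* The constants $b\ge1$ and $\sigma,L,s>0$ are fixed.

(U) $U$ has a density on $[0,1]^d$ with values in $[1/b,b]$.

(E) $E[\varepsilon|U]=0$ and $E[\varepsilon^2|U]\le\sigma^2$.

(H) The partial derivatives of $f$ of orders $0,\ldots,m$ are bounded by $L$. Those of order $m$ are Hölder continuous with exponent $s-m$ and constant $L$.

Neither the design density nor the conditional variance needs to be continuous.

Write $\ell=\log n$ and $\gamma=s-\nu$. The choice of $h$ gives $nh^{2s+d}\asymp\ell$ and $h^\gamma\asymp\psi_n$. By (H), on a cube $Q$ of side $\zeta$, the Taylor polynomial $f_Q$ of degree $m$ at $u_Q$ satisfies

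$$
|f-f_Q|\le C\zeta^s,\qquad |g-\partial_1^\nu f_Q|\le C\zeta^\gamma. \tag{4.1}
$$

We use two classical facts from approximation theory [DeVore and Lorentz (1993)].

- *Bernstein's inequality.* A polynomial of degree $K$ bounded by $1$ on $[-1,1]$ is bounded by $(1+\sqrt2)^K$ on the complex unit circle. Its coefficients are therefore at most $3^K$ in absolute value.
- *Jackson's theorem.* If the $j$th derivative of a function on $[-1,1]$ is Hölder continuous with exponent $\alpha\in(0,1]$ and constant $M$, then its best polynomial approximation of degree $K>j$ has uniform error at most $C_jMK^{-j-\alpha}$.

4.2. *Proofs.* Lemmas 1–5 are stated and proved in the Appendix.

PROOF OF THEOREM 1. Put $\tau_0=2^{-(\nu+d)}$ and $\tau_1=2^{\gamma/2}$. By (2.2),

$$
\tau_0^{-J}\le h^{-\kappa},\qquad \tau_1^{-J}\le Ch^{\kappa\gamma/(2\nu+2d)},\qquad nh_J^d\ge nh^{d+\kappa}\ge ch^{-s}.
$$

Let $\mathcal E$ be the event that the conclusion of Lemma 2 holds and that, for the second half of the sample, the conclusion of Lemma 1 holds on every cube of side $h_0,\ldots,h_J$. There are $O(n)$ such cubes, so $P(\mathcal E^c)\le Cn^{-2}$. We work on $\mathcal E$, and all expectations in this proof are conditional on $\mathcal F$.

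By Lemma 1, for all $x$ and $0\le j\le J$,

$$
\sum_i|w_{ij}(x)|\le Ch_j^{-\nu},\qquad \Big\{\sum_iw_{ij}(x)^2\Big\}^{1/2}\le C2^{j(\nu+d/2)}\psi_n\ell^{-1/2}. \tag{4.2}
$$

Fix $x$. Let $\delta_j=\sum_iw_{ij}(x)(f-\tilde f)(U_i)/(B\psi_n)$. The fit reproduces polynomials of degree $m$, and $\tilde f$ is such a polynomial on the cube in question. Hence (4.1) and (4.2) give

$$
|\delta_j-\delta(x)|\le C2^{-j\gamma}.
$$

Put $\mu_i(\tau)=EG_i(x,\tau)$ and $D(\tau)=\sum_i\mu_i(\tau)$. Then $D(\tau)=\delta_0+\sum_{j=1}^J\tau^j(\delta_j-\delta_{j-1})$, and therefore

$$
\sup_{|\tau|\le\tau_1}|D(\tau)|\le C,\qquad |D(1)-\delta(x)|\le C2^{-J\gamma}. \tag{4.3}
$$

On the circle $|\tau|=\tau_0$, the bounds (4.2) multiplied by $\tau_0^j$ are summable in $j$. Since $|f-\tilde f|\le Ch^s$, the triangle inequality and (E) give, on that circle,

$$
\sum_i|\mu_i|\le C,\qquad \sum_i|\mu_i|^2\le Ch^{2s},\qquad \sum_iE|G_i|^2\le C/\ell. \tag{4.4}
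$$

We first bound the second moment. The $G_i$ are conditionally independent, so for $|\tau|=\tau_0$,

$$
E|R_x(z,\tau)|^2=\prod_i\{1+2\operatorname{Re}(z\mu_i)+|z|^2E|G_i|^2\}\le\exp(C|z|+C|z|^2/\ell). \tag{4.5}
$$

Apply Cauchy's formula on $|z|=k$ and then Minkowski's inequality. For $1\le k\le\ell$ this yields $\|M_k(x,\tau)\|_{\mathcal F}\le k!\,k^{-k}e^{Ck}\le C^k$. By Lemma 3(i),

$$
\|\hat M_k(x)\|_{\mathcal F}\le C^kh^{-\kappa}. \tag{4.6}
$$

Next we bound the bias. The power $D^k$ is the sum of $\mu_{i_1}\cdots\mu_{i_k}$ over all $k$-tuples, while $EM_k$ is the sum over tuples with distinct entries. For $k=1$ they agree. For $k\ge2$ and $|\tau|=\tau_0$,

$$
|EM_k-D^k|\le\binom k2\Big(\sum_i|\mu_i|^2\Big)\Big(\sum_i|\mu_i|\Big)^{k-2}\le C^kh^{2s}. \tag{4.7}
$$

Lemma 3(i) now gives $|E\hat M_k(x)-[D^k]_J|\le C^kh^{2s-\kappa}\le C^kh^s$. By Lemma 3(ii) and (4.3),

$$
|[D^k]_J-D(1)^k|\le C^k\tau_1^{-J},\qquad |D(1)^k-\delta(x)^k|\le C^k2^{-J\gamma}.
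$$

Consequently, uniformly in $x$,

$$
|E\hat M_k(x)-\delta(x)^k|\le C^k(h^s+\tau_1^{-J}). \tag{4.8}
$$

We now aggregate. For $x$ in a cube $Q$ of side $h$, $\hat M_k(x)$ involves only responses with $U_i\in Q$. The integrals $\int_Qc\hat M_k$ are thus conditionally independent. By (4.6) and Minkowski's inequality, the standard deviation of their sum is at most

$$
C^kh^{-\kappa}\Big\{\sum_Q\Big(\int_Q|c|\Big)^2\Big\}^{1/2}\le C^kh^{-\kappa+d/(2r)}\|c\|_{r'}\le C^kh^\kappa\|c\|_{r'}.
$$

Here we used $\int_Q|c|\le h^{d/r}\|c\|_{r'}$ and $\|c\|_1\le\|c\|_{r'}$. Together with (4.8), this proves (3.1) for some $a\in(0,1]$.

Finally, Bernstein's inequality gives $|c_k(x)|\le3^K\omega(x)$ for $k\ge1$, and the term $k=0$ in (2.5) has no error. Hence

$$
\|\hat S(F)-S(F)\|_{\mathcal F}\le K(3C_0)^Kn^{-a}\|\omega\|_{r'}\le(6C_0)^Kn^{-a}\|\omega\|_{r'}.
$$

Taking $\epsilon=a/\{2\log(24C_0)\}$ gives (3.2). □

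PROOF OF THEOREM 2. Work on $\mathcal E$. If $\sup\tilde g>B\psi_n$, then $g$ is positive somewhere by (2.1), and the test correctly rejects.

Suppose then that $\sup\tilde g\le B\psi_n$, and let $A=\{x:\tilde g(x)\ge-B\psi_n\}$. By (2.1), $g<0$ outside $A$ and $|g|\le2B\psi_n$ on $A$. For the polynomials (2.6),

$$
S(F)=\int_AT_K\Big(1+\frac{g(x)}{2B\psi_n}\Big)dx.
$$

For $x\in A$ and $|t|\le1$, the argument of $T_K$ in (2.6) lies in $[0,2]$. Thus $\omega\le2T_K(2)\le2\cdot4^K$. By (3.2) and Chebyshev's inequality, $|\hat S(F)-S(F)|<1$ except with conditional probability $4n^{-a}$. It suffices to show that the test makes no error when this inequality holds.

Under $H_0$ the integrand is at most $1$. Hence $\hat S(F)<2$ and the test accepts.

Conversely, suppose that the test accepts, so that $S(F)<3$. Put $y=g_+/(2B\psi_n)$, which takes values in $[0,1]$. On this interval $\cosh\sqrt y\le1+y$, and so

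$$
T_K(1+y)\ge\cosh(K\sqrt y)\ge\tfrac12e^{K\sqrt y}.
$$

At points where $g\le0$, we have $F_x\{\delta(x)\}\ge-1=\frac12e^0-\frac32$. It follows that

$$
\frac12\int e^{K\sqrt y}\,dx-\frac32\le S(F)<3,\qquad\text{and hence}\qquad\int e^{K\sqrt y}\,dx<9.
$$

The inequality $v^{2p}\le(2p/e)^{2p}e^v$, $v\ge0$, now gives $\|y\|_p\le9^{1/p}\{2p/(eK)\}^2\le5p^2/K^2$ for finite $p$. Also $\|y\|_p\le1$ for all $p$. Acceptance therefore implies

$$
\|g_+\|_p\le2B\psi_n\min(1,5p^2/K^2)<C\rho_{n,p}
$$

for all $1\le p\le\infty$ simultaneously. □

PROOF OF THEOREM 3. Take a nonzero $\beta_0\in C_c^\infty(0,1)$ with $0\le\beta_0\le1$, and let $\beta(u)=\prod_{l=1}^d\beta_0(u_l)$. The function $\beta_0^{(\nu)}$ is positive on some open interval. We can therefore choose a smooth $1$-periodic function $q\ge0$ that vanishes on a nondegenerate closed subinterval of it and satisfies $q\ge-\beta_0^{(\nu)}$ on $[0,1]$.

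Let $f_0(u)$ be the $\nu$-fold integral, from $0$ to $u_1$, of $-\eta h^\gamma q(\cdot/h)$. For $\theta_Q\in[-1,1]$, indexed by the cubes of side $h$, define

$$
f_\theta(u)=f_0(u)+\eta h^s\sum_Q\theta_Q\,\beta\Big(\frac{u-u_Q}{h}\Big). \tag{4.9}
$$

The derivatives of $f_\theta$ of order at most $m$ are bounded by $C\eta$. Those of orders $m$ and $m+1$ are bounded by $C\eta h^{s-m}$ and $C\eta h^{s-m-1}$, respectively. Thus (H) holds if the constant $\eta>0$ is small. On $Q$,

$$
g_\theta(u)=\eta h^\gamma\Big\{\theta_Q(\partial_1^\nu\beta)\Big(\frac{u-u_Q}{h}\Big)-q\Big(\frac{u_1}{h}\Big)\Big\}.
$$

If $\theta_Q\in[-1,0]$, then $g_\theta\le0$ on $Q$. If $\theta_Q=t>0$, then $g_\theta\ge c\psi_nt$ on a fixed fraction of $Q$.

Let $K_1\asymp\ell$ be as in Lemma 4, and put

$$
p_0=\min\{p,(d/4)\log(1/h)\},\qquad t=(p_0/K_1)^2\le1.
$$

Draw the $\theta_Q$ independently from $\pi_0$, or independently from $\pi_1$, where these measures are given by Lemma 5(i). Under $\pi_0$ the null hypothesis always holds.

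Under $\pi_1$, the number of cubes with $\theta_Q=t$ is binomial with mean at least $h^{-d}e^{-2p_0}\ge h^{-d/2}$. With probability tending to one, uniformly in $p$, it exceeds half its mean. In that case

$$
\|(g_\theta)_+\|_p\ge c\psi_nt\,(e^{-2p_0}/2)^{1/p}\ge c'\psi_nt\ge c''\rho_{n,p}.
$$

By Lemma 4, the total variation distance between the two mixture distributions of the sample tends to zero. The sum of the maximal error probabilities of any test is therefore at least $1-o(1)$. A constant test attains the value $1$. □

PROOF OF THEOREM 4. Put $\rho=\psi_n/\ell$. We begin with the upper bound.

Let $j=\lceil r\rceil-1$. The derivative $\Phi^{(j)}$ is Hölder continuous on the whole line with exponent $r-j$. By Jackson's theorem,

$$
\sup_{|t|\le1}|F_x(t)-\Phi\{\tilde g(x)+B\psi_nt\}|\le C(\psi_n/K)^r\le C\rho^r.
$$

The best approximation depends continuously on $\tilde g(x)$, so it is measurable. On $\mathcal E$ we obtain $|S(F)-N^r|\le C\rho^r$.

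The function $\Phi^{1/r}$ is $1$-Lipschitz. On $\mathcal E$ this gives

$$
\omega(x)\le C\psi_n[\Phi^{1/r}\{g(x)\}+\psi_n]^{r-1},\qquad \|\omega\|_{r'}\le C\psi_n(N+\psi_n)^{r-1}.
$$

Since $n^{-a/2}\ell^r$ is bounded, (3.2) yields

$$
\|\hat S(F)-N^r\|_{\mathcal F}\le C\rho^r+Cn^{-a/2}\psi_n(N+\psi_n)^{r-1}\le C\rho(N+\rho)^{r-1}.
$$

Because $0\le N\le L$,

$$
|\hat N-N|\le\min\big\{|\hat S(F)-N^r|^{1/r},\ N^{1-r}|\hat S(F)-N^r|\big\}.
$$

Use the first bound and Jensen's inequality when $N\le\rho$, and the second bound otherwise. In both cases $\|\hat N-N\|_{\mathcal F}\le C\rho$ on $\mathcal E$. The event $\mathcal E^c$ adds at most $CL^2n^{-2}=o(\rho^2)$ to the mean squared error.

For the lower bound, use (4.9) with $f_0=0$ and a nonzero $\beta\in C_c^\infty((0,1)^d)$. Then

$$
N^r=(\eta h^\gamma)^r\,h^d\sum_Q\Psi(\theta_Q),\qquad \Psi(\theta)=\int\Phi(\theta\,\partial_1^\nu\beta).
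$$

Let $A_\pm=\|(\partial_1^\nu\beta)_\pm\|_r^r$. For $\Phi(t)=|t|^r$ we have $\Psi(\theta)=(A_++A_-)|\theta|^r$. For $\Phi(t)=t_+^r$ we have $\Psi(\theta)=A_+\theta_+^r+A_-\theta_-^r$. If $r$ is not an even integer, neither function is a polynomial.

If $r$ is even, the second function is not a polynomial provided that $A_+\ne A_-$, and this can be arranged. For $\nu=0$, take $\beta\ge0$. For $\nu\ge1$, take $\beta(u)=\beta_1(u_1)\prod_{l\ge2}\beta_0(u_l)$. Let $\beta_1^{(\nu)}$ be a narrow nonnegative bump of unit mass, minus a combination of $\nu$ fixed bumps that cancels its moments of orders $0,\ldots,\nu-1$. The cancellation makes $\beta_1$ compactly supported. As the first bump narrows, $A_+\to\infty$ while $A_-$ stays bounded.

Draw the $\theta_Q$ independently from $\pi_i$, $i=0,1$, as given by Lemma 5(ii). The variables $K_1\sin(V_i/K_1)$ converge to $V_i$ and are dominated in absolute value by $|V_i|$, which has all moments. Homogeneity of $\Psi$, dominated convergence and Chebyshev's inequality give

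$$
\Big(\frac{K_1N}{\eta h^\gamma}\Big)^r=h^d\sum_Q\Psi(K_1\theta_Q)\to E\Psi(V_i)\qquad\text{in probability}.
$$

The two limits differ. Thus, with probability tending to one, $N$ lies under the two priors in two intervals separated by $c\rho$. By Lemma 4, every estimator has error at least $c\rho/2$ with probability at least $1/2-o(1)$ under one of the priors. □

## APPENDIX

LEMMA 1. *Consider $n'$ observations satisfying* (U) *and a cube $Q$ of side $\zeta$. With probability at least $1-C\exp(-cn'\zeta^d)$, the cube contains at most $Cn'\zeta^d$ design points and the fit on $Q$ is unique. On the same event, each coefficient of the fit in the monomials of $(u-u_Q)/\zeta$ has the form $\sum_{U_i\in Q}\alpha_iY_i$, where the $\alpha_i$ depend only on the design and $|\alpha_i|\le C/(n'\zeta^d)$.*

PROOF. Let $Z(u)$ be the vector of these monomials, and put

$$
\hat\Gamma=(n'\zeta^d)^{-1}\sum_{U_i\in Q}Z(U_i)Z(U_i)^\top.
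$$

By (U), $E\hat\Gamma$ lies between $b^{-1}\Gamma$ and $b\Gamma$, where $\Gamma$ is the positive definite Gram matrix of the monomials on $[0,1]^d$. Apply Bernstein's exponential inequality to each entry. With the stated probability, the eigenvalues of $\hat\Gamma$ lie in $[c,C]$.

The diagonal entry of the constant monomial gives the bound on the number of points. The coefficient vector is $(n'\zeta^d)^{-1}\hat\Gamma^{-1}\sum_{U_i\in Q}Z(U_i)Y_i$, which gives the rest. □

LEMMA 2. *There are constants $B$ and $C$ such that, for every $P\in\mathcal P$, with probability at least $1-Cn^{-2}$,*

$$
\sup|\tilde f-f|\le Ch^s,\qquad \sup|\tilde g-g|\le B\psi_n.
$$

PROOF. Each block has $n'\ge cn/\ell$ observations, so $n'h^d\ge ch^{-2s}$. With probability $1-O(n^{-2})$, the conclusion of Lemma 1 holds for all blocks and all cubes of side $h$. Condition on such a design.

By (4.1) and (E), each fitted coefficient estimates the corresponding coefficient of $f_Q$ with mean squared error at most $C\{h^{2s}+(n'h^d)^{-1}\}\le C_1h^{2s}$. Its error exceeds $2\sqrt{C_1}h^s$ with probability at most $1/4$. By Hoeffding's inequality, the error of the median exceeds this bound with probability at most $\exp(-24\ell/8)=n^{-3}$. A union bound over the $O(n)$ coefficients, followed by (4.1), gives both assertions. □

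LEMMA 3. *Let $V$ be a polynomial, $0<\tau_0\le1/2$ and $\tau_1>1$. Then:*

(i) $\displaystyle |[V]_J|\le2\tau_0^{-J}\,\frac1{2\pi}\int_0^{2\pi}|V(\tau_0e^{\mathrm it})|\,dt$;

(ii) $\displaystyle |V(1)-[V]_J|\le\frac{\tau_1^{-J}}{\tau_1-1}\sup_{|\tau|=\tau_1}|V(\tau)|$.

PROOF. For any radius $\varrho$, Cauchy's formula bounds $|V_j|$ by $\varrho^{-j}$ times the average of $|V|$ over $|\tau|=\varrho$. Sum over $j\le J$ with $\varrho=\tau_0$, and over $j>J$ with $\varrho=\tau_1$. □

LEMMA 4. *Consider* (4.9) *with a uniform design and $N(0,\sigma^2)$ errors. There is a constant $C_2\ge4$ such that the following holds with $K_1=\lceil C_2\ell\rceil$. Let $\pi_0$ and $\pi_1$ be probability measures on $[-1,1]$ with equal moments up to order $K_1$. Then the two mixture distributions of the sample, obtained by drawing the $\theta_Q$ independently from $\pi_0$ or from $\pi_1$, are at total variation distance $O(1/n)$.*

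PROOF. With probability $1-O(1/n)$, every cube of side $h$ contains at most $2nh^d$ design points. Condition on such a design. The cubes are then independent. The data in $Q$ have a sufficient statistic with distribution $N(v_Q\theta_Q,1)$, where $v_Q^2\le Cnh^{2s+d}\le C_3\ell$.

Take $C_2\ge e^2C_3$. By the Cauchy–Schwarz inequality and the Hermite expansion of the normal likelihood ratio, the squared $L_1$ distance between the two mixture densities of this statistic is at most

$$
\sum_{k\ge0}\frac{v_Q^{2k}}{k!}\Big\{\int\theta^k\,d(\pi_0-\pi_1)\Big\}^2\le4\sum_{k>K_1}\Big(\frac{ev_Q^2}{k}\Big)^k\le4e^{-K_1}\le4n^{-4}.
$$

Summing the distances over the $O(n)$ cubes finishes the proof. □

LEMMA 5. *Let $K_1\ge1$ be an integer.*

(i) *For $0<t\le1$ there are probability measures $\pi_0$ on $[-1,0]$ and $\pi_1$ on $[-1,0]\cup\{t\}$, with equal moments up to order $K_1$, such that $\pi_1\{t\}\ge\exp(-2K_1\sqrt t)$.*

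(ii) *Let $\Psi$ be positively homogeneous of degree $r\ge1$ on the line, and not a polynomial. There are random variables $V_0,V_1$, which have all moments and do not depend on $K_1$, such that $E\Psi(V_0)\ne E\Psi(V_1)$ and the distributions $\pi_i$ of $\sin(V_i/K_1)$ have equal moments up to order $K_1$.*

PROOF. (i) Let $y_0,\ldots,y_{K_1}\in[-1,0]$ be the ordered points at which $T_{K_1}(1+2y)$ takes the values $\pm1$. Let $\lambda_j$ be the values at $t$ of the corresponding Lagrange basis polynomials. Then $t^k=\sum_j\lambda_jy_j^k$ for $0\le k\le K_1$.

Both the $\lambda_j$ and the values $T_{K_1}(1+2y_j)$ alternate in sign. Hence

$$
\sum_j|\lambda_j|=T_{K_1}(1+2t)=\cosh(2K_1\operatorname{arsinh}\sqrt t)\le\exp(2K_1\sqrt t).
$$

Put $\Lambda=\sum_j(\lambda_j)_+=1+\sum_j(\lambda_j)_-$. Let $\pi_0$ give mass $(\lambda_j)_+/\Lambda$ to $y_j$. Let $\pi_1$ give mass $(\lambda_j)_-/\Lambda$ to $y_j$ and mass $1/\Lambda$ to $t$. These measures have the required properties.

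(ii) Since $\Psi$ is not a polynomial, its distributional Fourier transform is not supported at the origin. There is thus a real Schwartz function $\varphi$ whose Fourier transform vanishes near the origin and for which $\int\varphi\Psi\ne0$. By homogeneity we may rescale $\varphi$ so that its transform vanishes on $[-1,1]$. In particular, $\int\varphi_+=\int\varphi_->0$.

Let $V_0$ and $V_1$ have densities proportional to $\varphi_+$ and $\varphi_-$. Then $E\Psi(V_0)\ne E\Psi(V_1)$. For $k\le K_1$, the function $\sin^k(v/K_1)$ is a trigonometric sum with frequencies in $[-1,1]$, so its integral against $\varphi$ is zero. □
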